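\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\av}[1]{\|#1\|_{\rm av}}

\title{Dimension-free inference for irreversible networks of diffusions observed at an arbitrary fixed lag}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the diffusion $dX_t=b(X_t)dt+dW_t$ in $\R^d$, observed at times $0,\Delta,\dots,n\Delta$. The lag $\Delta>0$ is fixed and arbitrary, and $d$ may be exponentially large in $n$. The drift is periodic and $s$-smooth, and its components interact along an unknown directed graph of degree at most $k$. Neither reversibility nor mixing is assumed. We prove that the transition law determines $b$, with a stability estimate whose constants do not depend on $d$. We deduce that the minimax rate in supremum norm is $(\log(nd)/n)^{s/(2s+4+k)}$ for $s\ge2+k/2$, that the directed graph can be found in polynomial time from order $\log d$ observations, and that posterior distributions contract at rates that involve $d$ only through $\log d$. The proofs extract the drift from the tails of the transition law, using a gradient bound for exponentially tilted diffusions.
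\end{abstract}

\section{Introduction}

Large systems of noisy interacting units are commonly described by a diffusion
\begin{equation}\label{sde}
dX_t=b(X_t)\,dt+dW_t,\qquad X_t\in\R^d,
\end{equation}
where $W$ is a standard Brownian motion. The drift records which units act on which others, and how. The data are typically snapshots $X_0,X_\Delta,\dots,X_{n\Delta}$, taken at a lag that is not small on the time scale of the dynamics. During one lag every influence spreads along the network, so the observed Markov chain is not sparse even if $b$ is. To recover $b$ one has to solve a nonlinear inverse problem in high dimension.

For scalar diffusions this low frequency problem is well understood. Gobet, Hoffmann and Rei\ss\ \cite{GHR} found the minimax rates, and Nickl and S\"ohl \cite{NS} showed that posterior distributions attain them. Nickl \cite{N} and Alberti et al.\ \cite{ABJN} treat the diffusivity of a reversible process in a fixed dimension. All these papers use the spectral theory of a self-adjoint generator. General periodic vector fields are studied by Nickl and Ray \cite{NR}, for a continuously observed path. The high-dimensional literature is separate. It concerns linear or parametric drifts, observed continuously \cite{GM,CMP} or at a high enough frequency \cite{BIM,APP}. A restriction to short times also appears in recent work on learning quantum many-body generators \cite{SZYW}. We know of no published result that recovers a high-dimensional irreversible drift at a general fixed lag.

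We show that this is possible at every lag, and that the price of the dimension is a factor $\log d$ in the sample size. Two obstacles have to be overcome.

$\bullet$ \emph{Irreversibility.} A network with a one-way edge does not have a gradient drift. Its invariant law may carry no information: if no $b_i$ depends on $x_i$, the uniform law on the torus is invariant whatever the network. The generator has complex spectrum, so the logarithm of the transition operator is ambiguous. This is the aliasing problem \cite{Ph,HS}. We avoid spectral theory altogether and tilt the transition law by $e^{\Lambda(X^i_\Delta-X^i_0)}$, which forces coordinate $i$ to travel far. We prove that this changes the logarithmic gradient with respect to the starting point by $\Lambda$ in direction $i$, up to an error $O(\Lambda^{5/6})$ \emph{summed over all $d$ directions} (Lemma \ref{tilt}). The identity stating that the generator commutes with the transition operator then isolates $b_i$, and gives the explicit inversion formula \eqref{inv}.

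$\bullet$ \emph{Dimension.} The transition density cannot be estimated when $d\gg\log n$, and long excursions are rare, so the inversion formula alone does not give good rates. We instead compare two drifts $b$ and $\tilde b$, and arrange that every error caused by a finite tilt, or by ignoring distant coordinates, is a small multiple of $b-\tilde b$. Such errors can be absorbed. Hence $\Lambda$ remains a constant, and only test functions of boundedly many coordinates are needed (Proposition \ref{core}).

Several ingredients are classical. The commutation identity was introduced as a source of moment conditions by Hansen and Scheinkman \cite{HS}. Lemma \ref{local} is a locality bound of Lieb--Robinson type \cite{LR}, and \eqref{ibp} is Bismut's integration by parts \cite{Bi}. Probing an operator with exponentially large solutions is familiar from the Calder\'on problem \cite{SU}. The Bayesian argument follows the testing approach of \cite{GV}, as does \cite{NS}.

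\section{Main results}

\subsection{A nonparametric model for networks of diffusions}

Fix $k\in\mathbb N$, $s\ge2$ and $B,\Delta>0$. Write $[d]=\{1,\dots,d\}$, $\T=\R/\Z$ and $x_J=(x_j)_{j\in J}$. Let $\Theta_s$ be the set of $\Z^d$-periodic drifts $b$ for which there are \emph{parent sets} $S_1,\dots,S_d\subset[d]$ such that
\begin{itemize}
\item[(i)] $|S_i|\le k$ for all $i$, and each $j$ belongs to at most $k$ of the sets;
\item[(ii)] $b_i$ depends only on $x_{S_i}$, and $\|b_i\|_{C^s}\le B$.
\end{itemize}
The $C^s$-norm is the maximum of the supremum norms of the partial derivatives of order at most $\lfloor s\rfloor$ and, if $s\notin\mathbb N$, of the H\"older seminorms of the highest ones. The parent sets are unknown. An example is the noisy Kuramoto model $b_i(x)=\theta_{i0}+\sum_j\theta_{ij}\sin2\pi(x_j-x_i)$ on a directed graph of bounded degree. The \emph{strength} of the edge $j\to i$ is $\osc_jb_i$, where
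\[
\osc_j\chi=\sup_{x,a}|\chi(x+a\e_j)-\chi(x)|
\]
and $\e_j$ is the $j$th unit vector.

We observe $Z_t=X_{t\Delta}\in\R^d$, $t=0,\dots,n$, from \eqref{sde}. The law of $X_0$ is arbitrary and does not depend on $b$. We write $p_b(x,y)$ for the transition density at lag $\Delta$, and for vector fields we set
\[
\|V\|_\infty=\max_i\|V_i\|_\infty,\qquad \av V^2=\frac1d\sum_{i=1}^d\|V_i\|_\infty^2 .
\]
Constants $c,C$ depend only on $k,s,B,\Delta$ and on their subscripts. \emph{They never depend on $d$.}

\subsection{Stability, minimax rates and network recovery}

Let $H(b,\tilde b)$ be the supremum, over $x\in\R^d$ and sets $J$ with $|J|\le21k^2$, of the Hellinger distance between the $J$-marginals of $p_b(x,\cdot)$ and $p_{\tilde b}(x,\cdot)$.

\begin{theorem}\label{stab}
For every $\Delta>0$, every $d$ and all $b,\tilde b\in\Theta_s$,
\[
\|b-\tilde b\|_\infty\le C\,H(b,\tilde b)^{s/(s+2)}.
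\]
\end{theorem}

\begin{theorem}\label{minimax}
Let $s\ge2+k/2$, $d>k$, $n\ge2$ and $\log(nd)\le n$. Then for every $\Delta>0$,
\[
c\Big(\frac{\log(nd)}n\Big)^{\frac s{2s+4+k}}\le\inf_{\hat b}\sup_{b\in\Theta_s}\E_b\|\hat b-b\|_\infty\le C\Big(\frac{\log(nd)}n\Big)^{\frac s{2s+4+k}},
\]
where the infimum is over all estimators based on $Z_0,\dots,Z_n$.
\end{theorem}

The exponent is that of a $k$-dimensional inverse problem that is ill-posed of order two. For $k=1$ it agrees with the exponent for a scalar drift of the same smoothness in \cite{GHR,NS}.

\begin{theorem}\label{graph}
For every $\Delta,\gamma>0$ there is an algorithm, using at most $C_\gamma nd^{C_\gamma}$ arithmetic operations, with the following property. If $b\in\Theta_2$, $n\ge C_\gamma\log(2d)$, and every edge of positive strength has strength greater than $4\gamma$, then with probability at least $1-(nd)^{-1}$ the algorithm returns exactly the directed edges of positive strength. For small $\gamma$ and large $d$, every procedure with error probability at most $1/4$ needs $n\ge c\log d$.
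\end{theorem}

\subsection{Contraction theorem}

For a Borel prior $\Pi$ on $\Theta_s$ the posterior distribution is
\[
d\Pi(b\mid Z_0,\dots,Z_n)\propto\prod_{t=1}^np_b(Z_{t-1},Z_t)\,d\Pi(b).
\]
In the next theorem $d$, $\Pi$ and $b_0$ may all depend on $n$.

\begin{theorem}\label{bayes}
Let the data be generated by $b_0\in\Theta_s$. Suppose that $\eps_n\to0$ and, for a fixed $C_0$,
\begin{equation}\label{mass}
\Pi(b:\av{b-b_0}\le\eps_n)\ge e^{-C_0nd\eps_n^2}.
\end{equation}
\begin{itemize}
\item[(a)] If $\eps_n^2\ge n^{-2s/(2s+k)}+n^{-1}\log d$, then for every $\gamma<2s/(2s+4+k)$,
\[
\Pi(b:\av{b-b_0}>\eps_n^\gamma\mid Z_0,\dots,Z_n)\to0\quad\text{in probability}.
\]
\item[(b)] Suppose that the components of $b_0$, and of $\Pi$-almost every $b$, are trigonometric polynomials of degree at most a fixed $q$. If $\eps_n^2\ge n^{-1}\log(nd)$, the same conclusion holds with $M\eps_n$ in place of $\eps_n^\gamma$, for a large constant $M$.
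\end{itemize}
\end{theorem}

\subsection{Examples of prior distributions}

Draw $(S_1,\dots,S_d)$ uniformly from the families allowed by (i), of which there are at most $(d+1)^{kd}$. Let $s>2$ be non-integer and let $(\psi_{lr})$ be sufficiently regular periodic wavelets. Put
\[
b_i(x)=\sum_{l,r}2^{-l(s+|S_i|/2)}\,u_{ilr}\,\psi_{lr}(x_{S_i}),\qquad u_{ilr}\text{ i.i.d.\ uniform on }[-B',B'].
\]
This prior lives on $\Theta_s$ if $B$ is large in terms of $B'$ \cite[Chapter 4]{GN}. Let $b_0$ have such an expansion with coefficients in $[-B',B']$. To obtain $\|b-b_0\|_\infty\le\eps$ it suffices to draw the correct sets and to match $C\eps^{-k/s}$ coefficients per node within $c\eps$. Hence \eqref{mass} holds with
\[
\eps_n=(n^{-1}\log n)^{s/(2s+k)}+(n^{-1}\log d)^{1/2}.
\]
For the Kuramoto model, with a uniformly drawn graph and uniform priors on the bounded coefficients $\theta_{ij}$, the same count and part (b) give contraction at the rate $(\log(nd)/n)^{1/2}$.

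\begin{remark}[Scope]
Some hypothesis of our kind is needed to exclude aliasing. Linear drifts are not identified \cite{Ph}, and if only $X$ modulo $\Z^d$ is recorded then $b\equiv0$ and $b\equiv\e_1/\Delta$ give the same data. Unlike \cite{GHR,NS}, we take the diffusion coefficient as known. The rate in Theorem \ref{bayes}(a) is slower than that of Theorem \ref{minimax}, and we do not claim that it is sharp. The estimator in Theorem \ref{minimax} is not shown to be computable in polynomial time. The constants in all the theorems are very large.
\end{remark}

\section{Proofs I: Locality and tails of the transition law}\label{sec1}

\subsection{The tilted semigroup}

Fix $b,\tilde b\in\Theta_2$ with parent sets $S_l,\tilde S_l$, and put $V=b-\tilde b$. Objects with a tilde refer to $\tilde b$. Join $l\ne j$ by an edge if $j\in S_l\cup\tilde S_l$ or $l\in S_j\cup\tilde S_j$. This graph has degree at most $4k$. Let $\rho$ be its distance, let $\cB_r(i)$ be its balls, and set $\omega=8k$. For a fixed node $i$ write
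\[
U=S_i\cup\tilde S_i,\qquad w_j=\omega^{-\rho(i,j)},\qquad v=v_i=\max_jw_j\|V_j\|_\infty .
\]
Then
\begin{equation}\label{sums}
|\cB_r(i)|\le\omega^r,\qquad\sum_jw_j\le2,\qquad\sum_{j\notin\cB_r(i)}w_j\le2^{-r},\qquad\sum_jw_j^2\|V_j\|_\infty\le2v .
\end{equation}
Coordinates outside the connected component of $i$ have $w_j=0$ and play no role in the estimates for node $i$. We use the characters $E_m(x)=e^{2\pi\mathrm i\,m\cdot x}$, the Laplacian $\nabla^2$, and the norm $\|g\|_*=\|g\|_\infty+\sum_j\|\partial_jg\|_\infty$.

For $\Lambda\ge0$ let $Y$ solve $dY_t=(b(Y_t)+\Lambda\e_i)dt+dW_t$. For periodic $\chi$ define
\begin{equation}\label{fk}
T_t\chi(x)=\E_x\big[e^{\Lambda(X^i_t-x_i)}\chi(X_t)\big]=e^{\Lambda^2t/2}\,\E_x\Big[e^{\Lambda\int_0^tb_i(Y_r)dr}\chi(Y_t)\Big].
\end{equation}
The second equality is the Cameron--Martin formula. This positive semigroup has generator
\[
A=\tfrac12\nabla^2+b\cdot\nabla+\Lambda\partial_i+\Lambda b_i+\tfrac12\Lambda^2,\qquad\text{and}\qquad\cV:=A-\tilde A=\Lambda V_i+V\cdot\nabla .
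\]
We abbreviate $T=T_\Delta$. For $t\le\Delta$ we have $c_\Lambda\le T_t1\le C_\Lambda$.

\begin{lemma}\label{local}
Let $p\ge1$ and $t\le\Delta$.
\begin{itemize}
\item[(a)] The derivatives of $Y_t$ with respect to its starting point satisfy, uniformly in $\Lambda\ge0$,
\[
|\partial_jY^l_t|\le C_p\,\omega^{-p\rho(l,j)},\qquad|\partial_j\partial_{j'}Y_t^l|\le C_p\,\omega^{-p\rho(l,j)-p\rho(l,j')}.
\]
\item[(b)] If $X$ and $\tilde X$ have the same starting point and Brownian motion, then $w_l|X^l_t-\tilde X^l_t|\le Cv$.
\item[(c)] If $\chi$ depends only on $x_J$, where $i\in J$ and $|J|\le q$, then
\[
\|\partial_jT_t\chi\|_\infty\le C_{p,q,\Lambda}\|\chi\|_{C^1}\omega^{-p\rho(J,j)},\qquad\|\partial_j\partial_lT_t\chi\|_\infty\le C_{p,q,\Lambda}\|\chi\|_{C^2}\omega^{-p\rho(J,j)-p\rho(J,l)}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We have $\frac d{dt}\partial_jY^l=\sum_{r\in S_l}\partial_rb_l(Y)\partial_jY^r$. So $y(t)=\max_l\omega^{p\rho(l,j)}|\partial_jY^l_t|$ satisfies $y(t)\le1+kB\omega^p\int_0^ty$, and Gronwall's lemma applies. The second derivatives satisfy the same linear equation with the source $\sum_{r,r'\in S_l}\partial_r\partial_{r'}b_l\,\partial_jY^r\partial_{j'}Y^{r'}$, which already obeys the claimed bound. For (b), $y(t)=\max_lw_l|X^l_t-\tilde X_t^l|$ satisfies $y(t)\le vt+kB\omega\int_0^ty$. For (c), differentiate the last expression in \eqref{fk}.
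\end{proof}

\subsection{Shifts of the path}

Let $\ell$ be a real Lipschitz function on $[0,t]$ and $F$ a bounded functional of the path. By Girsanov's theorem,
\begin{equation}\label{shift}
\E_{x+a\ell(0)\e_j}F(Y)=\E_x\big[\mathcal Z_aF(Y+a\ell\e_j)\big],\qquad\mathcal Z_a=\mathcal E\Big(\int\big(b(Y+a\ell\e_j)-b(Y)-a\dot\ell\e_j\big)\cdot dW\Big),
\end{equation}
where $\mathcal E$ is the stochastic exponential. Let $D_\ell F$ be the derivative of $F$ in the direction $\ell\e_j$. Differentiating at $a=0$ gives
\begin{equation}\label{ibp}
\ell(0)\,\partial_j\E_xF(Y)=\E_x[D_\ell F(Y)+F(Y)M],\qquad M=\int_0^t\big(\ell\,\partial_jb(Y)-\dot\ell\,\e_j\big)\cdot dW .
\end{equation}
At most $k$ components of $\partial_jb$ are non-zero, so $\langle M\rangle\le C\int(\ell^2+\dot\ell^2)$. Taking $\ell(r)=1-r/\Delta$ yields
\begin{equation}\label{smooth}
\|\partial_jT\chi\|_\infty\le C_\Lambda\|\chi\|_\infty .
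\end{equation}

A \emph{design} is the density $\nu$ on $\T^d$ of $X_\Delta$ modulo $\Z^d$, for some drift in $\Theta_2$ and some initial law. The next lemma takes the place of a mixing assumption.

\begin{lemma}\label{design}
For every design $\nu$, every $j$, every $J$ with $|J|\le q$, and almost every $x_J$,
\[
\int\nu\,dx_{J^c}\ge c_q,\qquad\int\big(\nu+|\partial_j\nu|+|\partial_j^2\nu|\big)dx_{J^c}\le C_q .
\]
\end{lemma}

\begin{proof}
We may assume a deterministic start. Consider a Brownian motion in $\R^q$ plus a bounded adapted drift. Its one-time marginals are those of a diffusion with unit covariance and a measurable drift obeying the same bound \cite[Theorem 4.6]{Gy}. The density of that diffusion has two-sided Gaussian bounds depending only on $q$, the time and the bound on the drift \cite{Ar}. Modulo $\Z^q$, the density at time $\Delta$ is therefore bounded above and below. Applied to $X^J$, this gives the bounds on $\nu$ itself.

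Now use \eqref{shift} with $\Lambda=0$ and $\ell(r)=r/\Delta$. It gives $\nu(y+a\e_j)=\nu(y)\E[\mathcal Z_a\mid X_\Delta\equiv y]$, where $\equiv$ is equality modulo $\Z^d$. Hence, as weak derivatives,
\[
\partial_j\nu=\nu\,\E[M\mid X_\Delta\equiv\cdot\,],\qquad\partial_j^2\nu=\nu\,\E[M^2-\langle M\rangle+M'\mid X_\Delta\equiv\cdot\,],
\]
with $M'=\int\ell^2\partial_j^2b(X)\cdot dW$. The integrands of $M$ and $M'$ have Euclidean norm at most $C$. So both weights are bounded in modulus by $C\sum_\pm(\mathcal E(\pm M)+\mathcal E(\pm M'))$. Under each of these four changes of measure, $X^J$ is again a Brownian motion plus a bounded adapted drift, and the upper bound just quoted applies.
\end{proof}

\begin{lemma}\label{probe}
Given $q$ and $\eps>0$ there are $N$ and $C_{q,\eps}$ with the following property. If $|J|\le q$, $\max_j\|\partial_jg\|_\infty\le L$ and $\sum_{j\notin J}\|\partial_jg\|_\infty\le\eps L$, then for every design $\nu$,
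\[
\|g\|_\infty\le2\eps L+C_{q,\eps}\max_{|m|_1\le N}\Big|\int E_m\,g\,d\nu\Big|.
\]
\end{lemma}

\begin{proof}
Fix $z$ and let $F\ge0$ be a product of Fej\'er kernels in the variables $x_J-z_J$. With distances taken on the torus,
\[
|g(z)|\int F\,d\nu\le\Big|\int Fg\,d\nu\Big|+L\int F\,(\eps+|x_J-z_J|_1)\,d\nu .
\]
By Lemma \ref{design}, $\int F\,d\nu\ge c_q$, and $\int F|x_J-z_J|_1d\nu\le\eps c_q$ once the degree of $F$ is large.
\end{proof}

\subsection{Large tilts}

Let $\Lambda\ge\max(1,\Delta^{-3})$. Define a trigonometric polynomial peaked at the origin, and a family of probability measures $Q_x$, by
\[
\phi(y)=\prod_{l\in U}(2+\cos2\pi y_l)^{\lfloor\Lambda^{5/6}\rfloor},\qquad Q_x[\chi]=\frac{T(\chi\phi)(x)}{T\phi(x)} .
\]
The following lemma is the key to the paper. Its constants do not depend on $\Lambda$.

\begin{lemma}\label{tilt}
\emph{(a)} For all $j$ and $t\le\Delta$, both $|\partial_j\log T\phi|$ and $|\partial_j\log T_t1|$ are at most $C\Lambda^{5/6}w_j^2$.

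\emph{(b)} Let $|y_U|$ be the distance to the origin in $\T^U$. Then $\sup_xQ_x[|y_U|]\le\tau(\Lambda)$, where $\tau(\Lambda)\to0$ as $\Lambda\to\infty$ and $\tau$ depends only on $k,B,\Delta$.
\end{lemma}

\begin{proof}
(a) Let $(\chi,t)$ be $(\phi,\Delta)$ or $(1,t)$. Put
\[
\Phi_0=\Lambda\int_0^tb_i(Y_r)dr,\qquad\Phi=\Phi_0+\log\chi(Y_t),
\]
and let $\mathbb Q$ be the law on paths with density proportional to $e^\Phi$. By \eqref{fk} and Lemma \ref{local}(a),
\begin{equation}\label{far}
|\partial_j\log T_t\chi|=|\E^{\mathbb Q}\partial_j\Phi|\le C\Lambda t\,w_j^4 ,
\end{equation}
where $\partial_j\Phi$ is the pathwise derivative with respect to the starting point.

We claim that also $|\partial_j\log T_t\chi|\le C\Lambda^{2/3}$. Set $\theta=\Lambda^{-1/3}\le\Delta$. If $t\le\theta$ the claim follows from \eqref{far}. Otherwise apply \eqref{ibp} with $F=e^\Phi$ and $\ell(r)=(1-r/\theta)_+$. Since $\ell(t)=0$,
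\[
\partial_j\log T_t\chi=\E^{\mathbb Q}[D_\ell\Phi_0+M],\qquad|D_\ell\Phi_0|\le B\Lambda\theta,\qquad\langle M\rangle\le C/\theta .
\]
The functional $\Phi$ is bounded by $C\Lambda$. By Jensen's inequality, for real $\lambda$,
\[
\lambda\,\E^{\mathbb Q}M\le\log\E^{\mathbb Q}e^{\lambda M}\le C\Lambda+\log\E e^{\lambda M}\le C\Lambda+C\lambda^2/\theta .
\]
Taking $\lambda=\pm\sqrt{\Lambda\theta}$ gives $|\E^{\mathbb Q}M|\le C\sqrt{\Lambda/\theta}=C\Lambda^{2/3}$, and the claim follows. The geometric mean of this bound and \eqref{far} is (a).

(b) Let $t=\Delta$ and $\Xi(y)=\E_x[e^{\Phi_0}\phi(Y_\Delta-y)]$ for $y\in\T^U$. For $j\in U$ apply \eqref{ibp} to $F=e^{\Phi_0}\phi(Y_\Delta-y)$ with $\ell(r)=(1-(\Delta-r)/\theta)_+$. Now $\ell(0)=0$ and $\ell(\Delta)=1$. Hence $\partial_{y_j}\log\Xi(y)$ is the mean of $D_\ell\Phi_0+M$ under the law with density proportional to $F$. As in (a), it is at most $C\Lambda^{2/3}$ in modulus. Therefore
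\[
\Xi(0)\ge e^{-C\Lambda^{2/3}}\int\Xi=e^{-C\Lambda^{2/3}}\,\E_x[e^{\Phi_0}]\int\phi .
\]
For $\delta>0$ we obtain
\[
Q_x(|y_U|>\delta)\le e^{C\Lambda^{2/3}}\,\frac{\sup_{|y_U|>\delta}\phi}{\int\phi}\le C_\delta\exp(C\Lambda^{2/3}-c_\delta\Lambda^{5/6}),
\]
which tends to zero.
\end{proof}

Put $u=T\phi$. Since $AT=TA$ and $\tilde A\tilde T=\tilde T\tilde A$,
\[
\cV u-T\cV\phi=T\tilde A\phi-\tilde Au=(T-\tilde T)\tilde A\phi-\tilde A(T-\tilde T)\phi .
\]
The left side equals $\Lambda u\,(V_i-Q_x[V_i])+V\cdot\nabla u-T(V\cdot\nabla\phi)$. By Lemma \ref{tilt}(a) and \eqref{sums}, $|V\cdot\nabla u|\le C\Lambda^{5/6}vu$. Also $|V\cdot\nabla\phi|\le C\Lambda^{5/6}v\phi$. We arrive at the basic identity
\begin{equation}\label{basic}
u(x)\big(V_i(x)-Q_x[V_i]+\epsilon(x)\big)=\Lambda^{-1}\big[(T-\tilde T)\tilde A\phi-\tilde A(T-\tilde T)\phi\big](x),\qquad\|\epsilon\|_\infty\le C\Lambda^{-1/6}v .
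\end{equation}
Take $\tilde b=0$, with $\tilde S_i$ any set of at most $k$ nodes, and write $A^0=\frac12\nabla^2+\Lambda\partial_i+\frac12\Lambda^2$. Then Lemma \ref{tilt}(b) gives the inversion formula
\begin{equation}\label{inv}
\Big\|\,b_i-b_i(0)-\frac{TA^0\phi-A^0T\phi}{\Lambda\,T\phi}\Big\|_\infty\le C\big(\Lambda^{-1/6}+\tau(\Lambda)\big).
\end{equation}

\subsection{The difference of two semigroups}

Let $\vartheta$ be a smooth even function that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For $h\le1$ put
\[
K_h(z)=\sum_{m\in\Z}\vartheta(hm)e^{2\pi\mathrm imz},\qquad K_h^J(x)=\prod_{j\in J}K_h(x_j).
\]
Then $\int K_h=1$, $\|K_h^{(r)}\|_{L^p}\le C_rh^{-r-1+1/p}$ and $\int|K_h(z)||z|dz\le Ch$. Let $\cK_h$ denote convolution with $K_h$ in every variable. The bias
\[
\beta_i=\|V_i-\cK_hV_i\|_\infty
\]
is at most $Ch^s$ if $b,\tilde b\in\Theta_s$. It vanishes if $V_i$ is a trigonometric polynomial of degree at most $1/h$.

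\begin{lemma}\label{diff}
Let $\chi$ depend only on the coordinates in $\cB_2(i)$, and let $g=(T-\tilde T)\chi$.
\begin{itemize}
\item[(a)] $\|g\|_\infty\le C_\Lambda v\|\chi\|_{C^1}$.
\item[(b)] Given $\eps>0$ there is $N=N(\eps,\Lambda)$ such that, if $\|\chi\|_{C^2}\le1$, then for every design $\nu$,
\[
\|g\|_*\le\eps v+C_{\eps,\Lambda}\max_{m,m'}\Big|\int E_m\,(T-\tilde T)E_{m'}\,d\nu\Big|.
\]
The maximum is over $|m|_1,|m'|_1\le N$ with $m'$ supported in $\cB_2(i)$.
\end{itemize}
\end{lemma}

\begin{proof}
Constants here may depend on $\Lambda$. The function $g_t=(T_t-\tilde T_t)\chi$ solves $\partial_tg_t=Ag_t+\cV\tilde T_t\chi$ with $g_0=0$. By Lemma \ref{local}(c) and \eqref{sums}, $\|\cV\tilde T_t\chi\|_\infty\le Cv\|\chi\|_{C^1}$. This proves (a), for all $t\le\Delta$.

Let $\|\chi\|_{C^2}\le1$, and let $[\,\cdot\,]_j$ be the $\frac12$-H\"older seminorm in $x_j$. We first show that
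\begin{equation}\label{reg}
\|\partial_jg\|_\infty+[\partial_jg]_j\le Cvw_j^2 .
\end{equation}
Put $a(t)=\max_jw_j^{-2}\|\partial_jg_t\|_\infty$, which is bounded by Lemma \ref{local}(c). For fixed $j$ write $\partial_tg_t=A_jg_t+\Sigma_t$, where
\[
A_j=\tfrac12\nabla^2+\Lambda\partial_i+\sum_{l\notin\cB_1(j)}b_l\partial_l,\qquad\Sigma_t=\sum_{l\in\cB_1(j)}b_l\partial_lg_t+(\Lambda b_i+\tfrac12\Lambda^2)g_t+\cV\tilde T_t\chi .
\]
We claim that $\osc_j\Sigma_t\le Cw_j^2(a(t)+v)$. For the first sum this follows from the definition of $a$. For the terms containing $b_ig_t$, $g_t$ and $V_i\tilde T_t\chi$, use (a) and Lemma \ref{local}(c), noting that $b_i$ and $V_i$ depend on $x_j$ only if $w_j\ge1/\omega$. It remains to treat $\sum_lV_l\partial_l\tilde T_t\chi$. A term with $l\in\cB_1(j)$ has supremum at most $Cvw_l^{-1}w_l^3\le Cvw_j^2$. In any other term $V_l$ does not depend on $x_j$, so its oscillation is at most $\|V_l\|_\infty\|\partial_j\partial_l\tilde T_t\chi\|_\infty\le Cvw_j^2w_l$. Summing over $l$ proves the claim.

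Under the Markov generator $A_j$, coordinate $j$ is a Brownian motion with constant drift, independent of the other coordinates. Hence
\[
\|\partial_je^{tA_j}\Sigma\|_\infty\le Ct^{-1/2}\osc_j\Sigma,\qquad[\partial_je^{tA_j}\Sigma]_j\le Ct^{-3/4}\osc_j\Sigma .
\]
Duhamel's formula gives $a(t)\le C\int_0^t(t-r)^{-1/2}(a(r)+v)dr$. Iterating once and applying Gronwall's lemma yields $a\le Cv$. The second inequality above then completes \eqref{reg}.

To prove (b), first replace $\chi$ by $\cK_\eta\chi$. By (a) this changes $g$ by at most $C\eta v$ in supremum norm. The new function satisfies \eqref{reg}, and it is a combination of the $(T-\tilde T)E_{m'}$ with coefficients bounded in terms of $\eta$. Apply Lemma \ref{probe} to it, with $J=\cB_r(i)$ and $r$ large. This proves (b) with $\|g\|_\infty$ in place of $\|g\|_*$. Finally, by \eqref{reg} and \eqref{sums}, for any $r$ and $\delta>0$,
\[
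\sum_j\|\partial_jg\|_\infty\le C2^{-r}v+2\omega^r\delta^{-1}\|g\|_\infty+C\delta^{1/2}v .
\]
Choose $r$ large and $\delta$ small, and then use the bound on $\|g\|_\infty$ with a smaller $\eps$.
\end{proof}

\section{Proofs II: The stability theorem}

We define the test functions in terms of constants $\Lambda_1,\Lambda_2,N$, to be chosen below. Let $\cA$ be the set of triples $\alpha=(i,\Lambda,m')$ with $i\in[d]$, $\Lambda\in\{\Lambda_1,\Lambda_2\}$ and $|m'|_1\le N$. Put
\[
f_\alpha(x,y)=e^{\Lambda(y_i-x_i)}E_{m'}(y),\qquad u^b_\alpha(x)=\int f_\alpha(x,y)p_b(x,y)dy=TE_{m'}(x),\qquad g_\alpha=u_\alpha^b-u_\alpha^{\tilde b}.
\]
Let $\cA_i$ consist of the triples with first entry $i$ and with $m'$ supported in $\cB_2(i)$. Let $\Psi_h$ consist of the functions
\[
E_m(x)\qquad\text{and}\qquad E_m(x)\,(\nabla^2K_h^R)(x-z),\qquad|m|_1\le N,\quad|R|\le k,
\]
where $z$ runs through the regular grid in $\T^R$ with $\lceil8\pi k/h\rceil$ points on each axis. Then $|\cA||\Psi_h|\le(2d/h)^C$. By Lemma \ref{design}, for $\psi\in\Psi_h$ and every design $\nu$,
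\begin{equation}\label{psi}
\|\psi\|_\infty\le Ch^{-k-2},\qquad\int|\psi|\,d\nu\le Ch^{-2},\qquad\int|\psi|^2d\nu\le Ch^{-k-4}.
\end{equation}
Define the local discrepancy
\[
\cD_i=\max_{\alpha\in\cA_i}\max_{\psi\in\Psi_h}\Big|\int\psi\,g_\alpha\,d\nu\Big|.
\]
The integral is a trigonometric polynomial in $z$, of degree at most $2/h$ in each variable. By Bernstein's inequality it is at most $2\cD_i$ in modulus for \emph{every} $z\in\T^R$.

\begin{proposition}\label{core}
There are $\Lambda_1,\Lambda_2,N,h_0$, depending only on $k,B,\Delta$, such that for all $d$, all $b,\tilde b\in\Theta_2$, every design $\nu$, all $h\le h_0$ and all $i$,
\[
\|V_i\|_\infty\le v_i\le C\max_j\,\omega^{-\rho(i,j)}(\cD_j+\beta_j).
\]
\end{proposition}

\begin{proof}
Put $\delta_i=\cD_i+\beta_i$. It suffices to show for every $i$ that
\begin{equation}\label{half}
\|V_i\|_\infty\le\tfrac12v_i+C\delta_i .
\end{equation}
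Indeed, the triangle inequality gives $\omega^{-\rho(i,j)}v_j\le v_i$. So \eqref{half} at all nodes $j$ implies $v_i\le\frac12v_i+C\max_j\omega^{-\rho(i,j)}\delta_j$.

\smallskip
\emph{Step 1: one tilt.} Let $\Lambda$ be one of the two exponents. For $x_U\in\T^U$ put
\[
\bar u(x_U)=\int u\,\nu\,dx_{U^c},\qquad\bar Q(x_U)=\frac1{\bar u(x_U)}\int T(V_i\phi)\,\nu\,dx_{U^c}.
\]
Each value of $\bar Q$ is an average of values $Q_x[V_i]$. By \eqref{smooth} and Lemma \ref{design}, $\bar u\ge c_\Lambda$ and $\bar u$ is $C_\Lambda$-Lipschitz, while $\bar Q$ is bounded by $v$ and is $L_\Lambda v$-Lipschitz. The constant $L_\Lambda$ does not depend on $N$ or $h$. We show that if $N$ is large and $h_0$ is small in terms of $\Lambda$, then
\begin{equation}\label{step1}
\|V_i-\bar Q\|_\infty\le C_1\Lambda^{-1/6}v+C_\Lambda\delta_i,
\end{equation}
with $C_1$ independent of $\Lambda$.

Let $h\le\eta\le1$, let $z\in\T^U$, and let $R\subset U$ with $|R|\le k$. Put
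\[
P(x)=K_h^R(x-z)\,K_\eta^{U\setminus R}(x-z),\qquad\cK^RV_i(z)=\int PV_i\,dx_U .
\]
Then $\int P=1$, $\int|P|\le C$ and $\int|P||x_U-z|\le C\eta$, the integrals being over $\T^U$. We integrate \eqref{basic} against $P\,d\nu$. Using the Lipschitz bounds on $\bar u$ and $\bar Q$, the left side becomes
\[
\bar u(z)\big[\cK^RV_i(z)-\bar Q(z)+O(\Lambda^{-1/6}v)\big]+O_\Lambda(\eta v),
\]
where the first implicit constant does not depend on $\Lambda$.

On the right side put $g=(T-\tilde T)\phi$ and $g'=(T-\tilde T)\tilde A\phi$. Both $\phi$ and $\tilde A\phi$ depend only on $\cB_2(i)$ and have $C^2$-norm at most $C_\Lambda$. The term $g'$ and the lower order part of $\tilde Ag$ contribute at most $C_\Lambda(\|g'\|_\infty+\|g\|_*)$. For $j\notin R$, one integration by parts and Lemma \ref{design} give
\[
\Big|\int P\,\partial_j^2g\,d\nu\Big|\le C\eta^{-1}\|\partial_jg\|_\infty .
\]
For $j\in R$ we write
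\[
\int P\,\partial_j^2g\,d\nu=\int(\partial_j^2P)\,g\,d\nu-\int P\,(2\partial_jg\,\partial_j\nu+g\,\partial_j^2\nu)\,dx .
\]
The last integral is at most $C\|g\|_*$ in modulus, again by Lemma \ref{design}. Since $K_\eta^{U\setminus R}$ and $\phi$ are trigonometric polynomials, $|\sum_{j\in R}\int(\partial_j^2P)g\,d\nu|\le C_{\Lambda,\eta}\cD_i$ once $N$ is large. Altogether,
\[
|\cK^RV_i(z)-\bar Q(z)|\le C\Lambda^{-1/6}v+C_\Lambda\eta v+C_{\Lambda,\eta}\big(\cD_i+\|g\|_*+\|g'\|_\infty\big).
\]
Choose $\eta$ with $C_\Lambda\eta\le\Lambda^{-1/6}$, and require $h_0\le\eta$. Then apply Lemma \ref{diff}(b) to $g$ and $g'$, with $\eps$ small in terms of $\Lambda$ and $\eta$. The right side becomes at most $C\Lambda^{-1/6}v+C_\Lambda\cD_i$.

The function $V_i$ may depend on $2k$ variables, whereas $|R|\le k$. However,
\[
\cK_hV_i=\big(\cK^{S_i}+\cK^{\tilde S_i}-\cK^{S_i\cap\tilde S_i}\big)V_i .
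\]
To see this, note that on $b_i$ the first operator acts as $\cK_h$ and the other two cancel, and argue symmetrically for $\tilde b_i$. The three choices of $R$ and the definition of $\beta_i$ now give \eqref{step1}.

\smallskip
\emph{Step 2: $V_i$ is nearly constant.} Put $\eps=1/18$. Enlarge $C_1$ so that, by Lemma \ref{tilt}(a), also $|V\cdot\nabla\log T_t1|\le C_1\Lambda^{5/6}v$. Choose $\Lambda_1\ge\max(1,\Delta^{-3})$ with $C_1\Lambda_1^{-1/6}\le\eps$. Then choose $\Lambda_2\ge\Lambda_1$ with $L_{\Lambda_1}\tau(\Lambda_2)\le\eps$. Finally choose $N$ and $h_0$ so that Step 1 applies to both exponents. By \eqref{step1} for $\Lambda_1$,
\[
|V_i(y)-V_i(0)|\le2\eps v+L_{\Lambda_1}v\,|y_U|+C\delta_i\qquad\text{for all }y.
\]
Integrate this against the measures $Q_x$ that belong to $\Lambda_2$. By Lemma \ref{tilt}(b), $|Q_x[V_i]-V_i(0)|\le3\eps v+C\delta_i$ for all $x$. Hence \eqref{step1} for $\Lambda_2$ gives
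\begin{equation}\label{step2}
\|V_i-V_i(0)\|_\infty\le4\eps v+C\delta_i .
\end{equation}

\emph{Step 3: the constant.} Take $\Lambda=\Lambda_1$. Duhamel's formula reads
\[
(T-\tilde T)1=\Lambda\int_0^\Delta\tilde T_{\Delta-t}\Big[T_t1\cdot\big(V_i+\Lambda^{-1}V\cdot\nabla\log T_t1\big)\Big]dt .
\]
By \eqref{step2}, the expression in round brackets is within $5\eps v+C\delta_i$ of the number $V_i(0)$. The semigroups are positive, and $\tilde T_{\Delta-t}T_t1\ge c$. Integrating against $\nu$ therefore gives
\[
\cD_i\ge c\,\big(|V_i(0)|-5\eps v-C\delta_i\big).
\]
Together with \eqref{step2} this yields $\|V_i\|_\infty\le9\eps v+C\delta_i$, which is \eqref{half}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
For $\alpha\in\cA_i$, the function $f_\alpha(x,\cdot)$ depends on at most $|\cB_2(i)|\le21k^2$ coordinates. Its second moment is bounded under both transition laws. By the Cauchy--Schwarz inequality, $\|g_\alpha\|_\infty\le CH$, where $H=H(b,\tilde b)$. Proposition \ref{core} with any design, together with \eqref{psi}, gives $\|V\|_\infty\le C(h^{-2}H+h^s)$ for all $h\le h_0$. Take $h=H^{1/(s+2)}$, or let $h\to0$ if $H=0$. If this value exceeds $h_0$, use $\|V\|_\infty\le2B$.
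\end{proof}

\section{Proofs III: Minimax rates and network recovery}

Let $\cF_t=\sigma(Z_0,\dots,Z_t)$, and let $\nu_n$ be the empirical measure of $Z_1,\dots,Z_{n-1}$. Let $\nu$ be the reduction modulo $\Z^d$ of $\frac1{n-1}\sum_{t=1}^{n-1}p_b(Z_{t-1},\cdot)$. This is a design for every realisation of the data.

Suppose that $\xi_t$ is $\cF_{t+1}$-measurable, with $\E[\xi_t|\cF_{t-1}]=0$, $|\xi_t|\le a$ and $\E[|\xi_t|^2|\cF_{t-1}]\le\sigma^2$. Apply Bernstein's inequality for martingales \cite{Fr} to the even and the odd terms separately. With probability at least $1-8e^{-x}$,
\begin{equation}\label{bern}
\Big|\frac1{n-1}\sum_{t=1}^{n-1}\xi_t\Big|\le C\Big(\sigma\sqrt{\frac xn}+\frac{ax}n\Big).
\end{equation}
For $\kappa\in(0,1]$ we use the truncated test functions
\[
f^h_\alpha(x,y)=\min\big(e^{\Lambda(y_i-x_i)},h^{-\kappa}\big)E_{m'}(y).
\]
Since $|X^i_\Delta-x_i|\le B\Delta+|W^i_\Delta|$, truncation changes conditional means by at most $C_{p,\kappa}h^p$, for every $p$.

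\subsection{Upper bound in Theorem \ref{minimax}}

Put $L=\log(nd)$, $h=(L/n)^{1/(2s+4+k)}$ and $\kappa=1$. We may assume that $h$ is below any given constant, since otherwise the bound is trivial. For $\tilde b\in\Theta_s$ define
\[
\hat D(\tilde b)=\max_{\alpha\in\cA}\max_{\psi\in\Psi_h}\Big|\frac1{n-1}\sum_{t=1}^{n-1}\psi(Z_t)\big[f^h_\alpha(Z_t,Z_{t+1})-u_\alpha^{\tilde b}(Z_t)\big]\Big|.
\]
Let $\hat b$ minimise $\hat D$ up to $h^s$, chosen measurably from a countable dense subset of $\Theta_s$. Each application of \eqref{bern} below is combined with a union bound, and the total probability of failure is at most $(nd)^{-1}$.

By \eqref{psi}, the centred summands in $\hat D(b)$ satisfy $\sigma^2\le Ch^{-k-4}$ and $a\le Ch^{-k-3}$. Taking $x=CL$ gives $\hat D(b)\le Ch^s$, and so $\hat D(\hat b)\le Ch^s$. With $g_\alpha=u^b_\alpha-u^{\hat b}_\alpha$ it follows that
\begin{equation}\label{emp}
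\max_{\alpha,\psi}\Big|\int\psi g_\alpha\,d\nu_n\Big|\le Ch^s .
\end{equation}
In the same way, $\int|\psi|\,d\nu_n\le Ch^{-2}$ for all $\psi\in\Psi_h$.

We must replace $\nu_n$ by $\nu$ in \eqref{emp}, although $\hat b$ depends on the data. Define $\varrho$ by $3\varrho=2s-k(s+2)/s$. It is positive because $s\ge2+k/2$. We claim that for each $\alpha$ the class $\{u^{\tilde b}_\alpha:\tilde b\in\Theta_s\}$ has a $Ch^{s+2}$-net in supremum norm whose cardinality has logarithm at most
\begin{equation}\label{entropy}
Ch^{-\varrho-k(s+2)/s}L .
\end{equation}
Let $J=\{i\}\cup\operatorname{supp}m'$, and let $\rho$ be the distance in the graph of $\tilde b$ alone. For any $b'\in\Theta_s$, Duhamel's formula and Lemma \ref{local}(c) give
\[
\|u^{\tilde b}_\alpha-u^{b'}_\alpha\|_\infty\le C_p\sum_l\omega^{-p\rho(J,l)}\|\tilde b_l-b'_l\|_\infty .
\]
Put $\delta=h^{s+2}$, and let $r$ be the least integer with $\omega^{-(p-1)r}\le\delta$. If $\rho(J,l)>r$, set $b'_l=0$. Otherwise let $b'_l$ approximate $\tilde b_l$ within $\delta$, chosen from a fixed net of the $C^s$-ball in the same variables. That net has log-cardinality at most $C\delta^{-k/s}$ \cite[Chapter 4]{GN}. The resulting error is at most $C_p\delta$. For $p$ large, at most $C\omega^r\le Ch^{-\varrho}$ components of $b'$ are non-zero. Each is specified by its index, its parents and an element of the net, which proves \eqref{entropy}.

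For $g=u^b_\alpha-u^{b'}_\alpha$ with $b'$ as above, apply \eqref{bern} to $\xi_t=(\psi g)(Z_t)-\E[(\psi g)(Z_t)|\cF_{t-1}]$, with $x$ a multiple of \eqref{entropy}. This gives $|\int\psi g\,d(\nu_n-\nu)|\le Ch^\varrho\|g\|_\infty$ for all these $g$. Passing from the net to $g_\alpha$ costs at most $Ch^{s+2}\int|\psi|\,d(\nu_n+\nu)\le Ch^s$. By \eqref{emp} and Lemma \ref{diff}(a), the pair $(b,\hat b)$ therefore satisfies
\[
\max_i\cD_i\le Ch^s+Ch^\varrho\|\hat b-b\|_\infty .
\]
For small $h$, Proposition \ref{core} yields $\|\hat b-b\|_\infty\le Ch^s$. The exceptional event adds at most $2B/(nd)\le Ch^s$ to the risk. \qed

\subsection{Lower bound in Theorem \ref{minimax}}\label{lower}

Let $1/h$ be the least integer that is at least $3(n/L)^{1/(2s+4+k)}$. Fix a non-zero $\zeta\in C_c^\infty((0,1)^k)$ and a small $a>0$. For each of the $h^{-k}$ grid cubes of side $h$ in $\T^k$, with corner $z$, put
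\[
\zeta_z=ah^{s+2}\zeta\big((x_{[k]}-z)/h\big),\qquad\varphi_z=\nabla^2\zeta_z .
\]
The drifts $\varphi_z\e_i$ with $i>k$ belong to $\Theta_s$ and are $cah^s$-separated. Their number is $M=(d-k)h^{-k}\ge3$. Since $\log n\le\log L+C\log(1/h)$ and $\log L\le L/2$, we have $\log M\ge cL$.

Compare one of these drifts with $b=0$. Under both, $X^{[k]}$ is a Brownian motion. Given its path, $X^i_\Delta-x_i$ has law $N(I,\Delta)$ under the first and $N(0,\Delta)$ under the second, where $I=\int_0^\Delta\varphi_z(X_t)dt$. Let $I,I'$ be independent copies given $X^{[k]}_\Delta$. The $\chi^2$-divergence between the transition laws from $x$ is
\[
\E_xe^{II'/\Delta}-1\le C\,\E_x\big(\E_x[I\mid X_\Delta^{[k]}]\big)^2+Ca^2h^{2s}\,\E_xI^2 .
\]
We average this over $x_{[k]}\in\T^k$. Given the increment $\xi$ of $X^{[k]}$, the conditional mean of $\int_0^\Delta E_m(X_t)dt$ is
\[
E_m(x)\int_0^\Delta E_m(t\xi/\Delta)\,e^{-2\pi^2|m|^2t(\Delta-t)/\Delta}dt ,
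\]
and the integral has modulus at most $C|m|^{-2}$. By Parseval's identity in $x$, the first term averages to at most
\[
C\sum_{m\ne0}|\hat\varphi_z(m)|^2|m|^{-4}\le C\|\zeta_z\|_{L^2}^2\le Ca^2h^{2s+4+k}.
\]
Similarly, the average of $\E_xI^2$ is at most $C\sum_{m\ne0}|\hat\varphi_z(m)|^2|m|^{-2}\le Ca^2h^{2s+2+k}$, so the second term is of smaller order.

For $t\ge1$ the density of $Z_t^{[k]}$ modulo $\Z^k$ is bounded. By Girsanov's theorem, the first transition has Kullback--Leibler divergence at most $Ca^2$. The chain rule therefore bounds the divergence between the laws of the samples by
\[
Ca^2(nh^{2s+4+k}+1)\le Ca^2L .
\]
For small $a$ this is at most $\frac1{10}\log M$, and the lower bound follows from \cite[Theorem 2.5]{Ts}. \qed

\subsection{Proof of Theorem \ref{graph}}

Constants here may depend on $\gamma$. For each node $i$ and each set $U$ with $|U|\le2k$, let $\phi$ be the peaked function built on $U$. Put $u=T\phi$ and $u^\circ=TA^0\phi$. Call $U$ \emph{valid} if $U=S_i\cup S'$ for some $S'$ with $|S'|\le k$. For a smooth probability density $K\ge0$ on $\T^U$ define
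\[
b_{i,U}(z)=\frac{\int K(x_U-z)\,(u^\circ-A^0u)(x)\,dx}{\Lambda\int K(x_U-z)\,u(x)\,dx}.
\]
Fix $\Lambda$ large and let $K$ have small support. By \eqref{inv}, $\|b_{i,U}-(b_i-b_i(0))\|_\infty\le\gamma/6$ for valid $U$. After an integration by parts all derivatives fall on $K$, and the denominator is at least $c$. So there is a constant $\eps>0$ such that estimates of $u$ and $u^\circ$ with supremum error at most $\eps$ give a plug-in estimate with
\begin{equation}\label{plug}
\|\hat b_{i,U}-(b_i-b_i(0))\|_\infty\le\gamma/3\qquad\text{for valid }U.
\end{equation}

We construct such an estimate of $u$; the construction for $u^\circ$ is the same. Let $\mathcal G$ be the set of $g\in C^1(\T^d)$ with $\|g\|_*\le C_2$ such that, for every $r\ge0$, some set $J$ with $|J|\le\omega^r$ satisfies $\sum_{j\notin J}\|\partial_jg\|_\infty\le C_22^{-r}$. By Lemma \ref{local}(c) and \eqref{sums}, $u,u^\circ\in\mathcal G$ for valid $U$ and a suitable $C_2$. Freezing the coordinates outside $J$ preserves $\mathcal G$. By the Arzel\`a--Ascoli theorem, $\mathcal G$ therefore has a $\delta$-net $\mathcal N\subset\mathcal G$ that consists of a fixed finite list of functions of boundedly many variables, evaluated at all choices of these variables. Thus $|\mathcal N|\le C_\delta d^{C_\delta}$. Let $\hat u$ minimise, over $g\in\mathcal N$,
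\[
\max_{|m|_1\le N'}\Big|\frac1{n-1}\sum_{t=1}^{n-1}E_m(Z_t)\Big[\min\big(e^{\Lambda(Z^i_{t+1}-Z^i_t)},\delta^{-1}\big)\phi(Z_{t+1})-g(Z_t)\Big]\Big|.
\]
Suppose $n\ge C_{\delta,N'}\log(2d)$. By \eqref{bern} and a union bound over $i,U,m,g$, with probability at least $1-(nd)^{-1}$ every such average is within $C\delta$ of $\int E_m(u-g)\,d\nu$. For valid $U$ it follows that $\max_m|\int E_m(u-\hat u)\,d\nu|\le C\delta$. Both $u$ and $\hat u$ lie in $\mathcal G$, so Lemma \ref{probe} applies to their difference, with constants independent of $\delta$. Choosing $N'$ large and then $\delta$ small gives $\|u-\hat u\|_\infty\le\eps$.

It remains to select the parents. Accept a set $S$ with $|S|\le k$ if
\[
\|\hat b_{i,S}-\hat b_{i,S\cup S'}\|_\infty\le2\gamma/3\qquad\text{for all }S'\text{ with }|S'|\le k .
\]
By \eqref{plug}, $S_i$ is accepted. Taking $S'=S_i$ shows that every accepted $S$ satisfies $\|\hat b_{i,S}-(b_i-b_i(0))\|_\infty\le\gamma$. Pick any accepted $S$, and report the edge $j\to i$ if and only if $\osc_j\hat b_{i,S}>2\gamma$. This returns the correct edges. Up to a relabelling of the variables, the functions $\hat b_{i,U}$ come from a finite list that does not depend on $d$, so each comparison takes constant time. The total cost is at most $Cnd^C$.

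For the last assertion, use the $d-k$ drifts $\varphi_0\e_i$ of Section \ref{lower} with $h$ and $a$ fixed. They have distinct graphs, and their samples are within Kullback--Leibler divergence $Cn$ of the sample under $b=0$. Fano's inequality gives $n\ge c\log d$. \qed

\section{Proofs IV: The contraction theorem}

The prior mass in \eqref{mass} is exponentially small in $nd$. We therefore need tests whose power adds up over all nodes. Let $\mathrm{Aff}_n(b,b_0)$ be the Hellinger affinity between the two laws of the sample.

\begin{lemma}\label{aff}
For $\kappa\in(0,1]$, $h\le c_\kappa$, $n\ge2$ and $b,b_0\in\Theta_2$,
\[
\mathrm{Aff}_n(b,b_0)\le\exp\Big(-c_\kappa\,nd\,h^{4+k+2\kappa}\big(\av{b-b_0}^2-C_\kappa\max_i\beta_i^2\big)_+\Big).
\]
\end{lemma}

\begin{proof}
Take $\tilde b=b_0$, and let constants depend on $\kappa$. Let $g^h_\alpha$ be $g_\alpha$ with $f_\alpha$ replaced by $f^h_\alpha$, and put
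\[
G(x)^2=\sum_i\sum_{\alpha\in\cA_i}|g^h_\alpha(x)|^2 .
\]

\emph{Step 1: $G$ controls $V$.} The $y$-gradient of $f_\alpha-f^h_\alpha$ is bounded by $Ce^{\Lambda(y_i-x_i)}$ and vanishes where this exponential is below $h^{-\kappa}$. Coupling the two processes as in Lemma \ref{local}(b) and using Gaussian tails gives $\|g_\alpha-g_\alpha^h\|_\infty\le Ch^3v_i$ for $\alpha\in\cA_i$. By \eqref{psi},
\[
\cD_i\le Ch^{-2-k/2}\max_{\alpha\in\cA_i}\|g^h_\alpha\|_{L^2(\nu)}+Chv_i .
\]
Insert this in Proposition \ref{core}. For small $h$ the last term is absorbed, because $\omega^{-\rho(i,j)}v_j\le v_i$. Square, sum over $i$ and use \eqref{sums}. For every design $\nu$ we obtain
\begin{equation}\label{G}
d\,\av V^2\le Ch^{-4-k}\int G^2d\nu+Cd\max_i\beta_i^2 .
\end{equation}

\emph{Step 2: one transition.} The Jacobian of any drift in $\Theta_2$ has operator norm at most $kB$. Hence its Markov semigroup satisfies $|\nabla P_tf|\le e^{kBt}P_t|\nabla f|$. For $f>0$, the Bakry--\'Emery interpolation \cite{BGL} then gives
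\[
P_\Delta(f\log f)-P_\Delta f\log P_\Delta f=\frac12\int_0^\Delta P_t\Big(\frac{|\nabla P_{\Delta-t}f|^2}{P_{\Delta-t}f}\Big)dt\le C\,P_\Delta\Big(\frac{|\nabla f|^2}f\Big).
\]
So each transition law satisfies a logarithmic Sobolev inequality with a constant free of $d$. By Herbst's argument, a $1$-Lipschitz function is sub-Gaussian under it, with variance proxy $C$.

Fix $x$, and let $F(y)=\operatorname{Re}\sum_i\sum_{\alpha\in\cA_i}\overline{g^h_\alpha(x)}f^h_\alpha(x,y)$. Each term involves boundedly many coordinates, and each coordinate occurs in boundedly many terms. Therefore $|\nabla F|\le Ch^{-\kappa}G(x)$. The mean of $F$ under $p_b(x,\cdot)$ exceeds its mean under $p_{b_0}(x,\cdot)$ by $G(x)^2$. For $\lambda>0$,
\[
\int\sqrt{p_bp_{b_0}}(x,y)\,dy\le\Big(\int e^{-\lambda F}p_b\Big)^{1/2}\Big(\int e^{\lambda F}p_{b_0}\Big)^{1/2}\le e^{(-\lambda/2+C\lambda^2h^{-2\kappa})G(x)^2}.
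\]
Optimising in $\lambda$, the left side is at most $e^{-\theta G(x)^2}$, where $\theta=ch^{2\kappa}\le1$.

\emph{Step 3: two transitions.} By Lemma \ref{local}(a) with $\Lambda=0$, $\|\partial_jg^h_\alpha\|_\infty\le C\omega^{-\rho(i,j)}$ for $\alpha\in\cA_i$, uniformly in $h$. By the Schur test the Jacobian of $(g_\alpha^h)_\alpha$ has bounded operator norm, so $|\nabla G^2|^2\le CG^2$. Put $\mathcal H(\lambda)=\log\int e^{-\lambda G(y)^2}p_{b_0}(x,y)dy$. The logarithmic Sobolev inequality for $f=e^{-\lambda G^2}$ reads $\lambda\mathcal H'-\mathcal H\le-C\lambda^2\mathcal H'$. Hence $(1+C\lambda)\mathcal H(\lambda)/\lambda$ is non-increasing, and
\[
\mathcal H(\lambda)\le-\frac\lambda{1+C\lambda}\int G(y)^2p_{b_0}(x,y)\,dy .
\]
By Step 2 and the Cauchy--Schwarz inequality, the affinity of two consecutive transitions from $x$ is at most
\[
\int\sqrt{p_bp_{b_0}}(x,y)\,e^{-\theta G(y)^2}dy\le e^{\mathcal H(2\theta)/2}\le\exp\Big(-c\,\theta\int G(y)^2p_{b_0}(x,y)\,dy\Big).
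\]
Apply \eqref{G} with the design given by $p_{b_0}(x,\cdot)$. The resulting bound does not depend on $x$, so it can be iterated $\lfloor n/2\rfloor$ times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bayes}]
Let $P^n_b$ be the law of the sample and put $\eta_n=nd\eps_n^2$, which tends to infinity. By Girsanov's theorem and data processing,
\begin{equation}\label{chi}
\E_b\big(dP^n_{b'}/dP^n_b\big)^2\le\exp\big(\Delta nd\,\av{b-b'}^2\big).
\end{equation}

In case (a), choose $\kappa$ with $\gamma<2s/(2s+4+k+2\kappa)$. Define $h$ by $h^{s+2+k/2+\kappa}=\eps_n$, and put $r_n=h^s=o(\eps_n^\gamma)$. In case (b), take $\kappa=1$ and a small fixed $h\le1/q$, so that all $\beta_i$ vanish, and put $r_n=\eps_n$. In both cases Lemma \ref{aff} shows that for large $M$,
\[
\mathrm{Aff}_n(b,b_0)\le e^{-cM^2\eta_n}\qquad\text{on }\ \Omega_n=\{b\text{ in the model}:\av{b-b_0}>Mr_n\}.
\]

The set $\Omega_n$ can be covered by $e^{C\eta_n}$ balls of $\av\cdot$-radius $\eps_n$ with centres in $\Omega_n$. Indeed, the metric entropy is at most $Cd(\log(2d)+\eps_n^{-k/s})$ in case (a) and at most $C_qd\log(2d/\eps_n)$ in case (b). For each centre, both error probabilities of the likelihood ratio test against $b_0$ are bounded by the affinity. By \eqref{chi} and the Cauchy--Schwarz inequality, its type two error is at most $e^{(\Delta-cM^2)\eta_n/2}$ on the whole ball. For large $M$, the maximum $\Upsilon_n$ of these tests satisfies
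\[
\E_{b_0}\Upsilon_n\to0,\qquad\sup_{b\in\Omega_n}\E_b(1-\Upsilon_n)\le e^{-(C_0+\Delta+2)\eta_n}.
\]

Let $\bar\Pi$ be the prior conditioned on the ball in \eqref{mass}. Jensen's inequality and \eqref{chi} give
\[
\E_{b_0}\Big(\int\frac{dP^n_b}{dP^n_{b_0}}\,d\bar\Pi(b)\Big)^{-1}\le e^{\Delta\eta_n}.
\]
By Markov's inequality and \eqref{mass}, with probability tending to one,
\[
\int\frac{dP^n_b}{dP^n_{b_0}}\,d\Pi(b)\ge e^{-(C_0+\Delta+1)\eta_n}.
\]
By Fubini's theorem, the expectation of $(1-\Upsilon_n)\Pi(\Omega_n\mid Z_0,\dots,Z_n)$ over this event is at most $e^{-\eta_n}$. This proves the theorem.
\end{proof}

\end{document}
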